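# A Constant Amount of Charity Guarantees (1−ε)-EFX

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every ε > 0, every fair-division instance with additive valuations has a (1−ε)-EFX allocation that leaves only O(ε⁻²⁰) goods unallocated. The bound does not depend on the number of agents or the number of goods, and the allocation can be found in deterministic polynomial time. The best previous bound for n agents was O(√(n/ε)), which is the limit of the rainbow-cycle method.

## 1. Introduction

There are $n$ agents and a finite set $M$ of indivisible goods. Agent $i$ has a nonnegative additive valuation $v_i$. An *allocation* $X=(X_1,\dots,X_n)$ consists of disjoint subsets of $M$. Its *pool*, or *charity*, is $P(X)=M\setminus\bigcup_i X_i$. It is *complete* if the pool is empty. We write $S+g$ and $S-g$ for adding and removing one element. The allocation is *$\alpha$-EFX* if
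$$v_i(X_i)\ge \alpha\, v_i(X_j-g)\qquad\text{for all } i,j \text{ and all } g\in X_j .$$
The case $\alpha=1$ is envy-freeness up to any good (EFX) [1].

Complete EFX allocations exist for three additive agents [2]. They need not exist for submodular valuations [3]. The additive case with $n\ge4$ is the central open problem of the area. Complete $0.618$-EFX allocations always exist [4], and a recent preprint raises this factor to $1/\sqrt2$ [5].

Following Caragiannis, Gravin and Huang [6] and Chaudhury, Kavitha, Mehlhorn and Sgouritsa [7], a line of work asks how few goods must go to charity for exact or nearly exact EFX. The known bounds, for fixed $\varepsilon$, are as follows.

| Guarantee | Unallocated goods | Source |
|---|---|---|
| EFX | $n-1$ | Chaudhury, Kavitha, Mehlhorn, Sgouritsa [7] |
| EFX | $n-2$ | Berger et al. [8]; Mahara [9] |
| $(1-\varepsilon)$-EFX | $O(n^{4/5})$ | Chaudhury, Garg, Mehlhorn, Mehta, Misra [10] |
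| $(1-\varepsilon)$-EFX | $n^{2/3+o(1)}$ | Berendsohn, Boyadzhiyska, Kozma [11] |
| $(1-\varepsilon)$-EFX | $O(\sqrt{n\log n})$ | Akrami et al. [12]; Chashm Jahan et al. [13] |
| $(1-\varepsilon)$-EFX | $O(\sqrt n)$ | Sivashankar [14] |
| $(1-\varepsilon)$-EFX | $O(1)$ | this paper |

All the earlier sublinear bounds use the rainbow cycle number of [10]. That reduction cannot give fewer than order $\sqrt{n/\varepsilon}$ goods [14]. We use a different argument and remove the dependence on $n$.

**Theorem 1.** *For every $\varepsilon\in(0,1)$, every instance with additive valuations has a $(1-\varepsilon)$-EFX allocation with $O(\varepsilon^{-20})$ unallocated goods. The implied constant is absolute. For rational values, such an allocation can be computed deterministically in time polynomial in the input size and $1/\varepsilon$.*

An instance has only finitely many allocations. So replacing our bound by $0$ for every $\varepsilon$ is equivalent to the additive EFX conjecture, which we do not settle.

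Like the main theorems of [10, 14], Theorem 1 bounds the *number* of unallocated goods. The earlier methods can also bound the value of the pool and preserve high Nash welfare. We claim neither property. We have not optimized the exponent.

## 2. The idea

The earlier algorithms improve an allocation until no improvement is left. We stop while the pool is still attractive to someone. The following observation shows why this helps.

**Proposition 2.** *Suppose the valuations are monotone and, for each agent, every set has a subset of at most $p$ goods with the same value. Then there is an exact EFX allocation with at most $p$ unallocated goods.*

*Proof.* Start with the empty allocation and repeat rule $U_1$ of [7]. That is, while someone envies the pool, choose an inclusion-minimal envied subset $Z$ of it, give $Z$ to an agent $t$ who envies it, and return her old bundle to the pool. This preserves EFX and increases total value, so it terminates.

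If no step is made, give all goods to any agent. Otherwise let $t$ and $Z$ come from the last step. Minimality gives $|Z|\le p$. Now give $t$ the whole final pool *instead of* $Z$. Nobody else envies that pool, and it contains the bundle with which $t$ satisfied EFX before the last step. So the result is EFX, and only $Z$ is unallocated. ∎

With additive valuations, the one leftover bundle may contain many goods. To handle this, we keep a constant number $R$ of different agents interested in the pool, and argue in three steps.

1. Starting from an interested agent, we pack almost all goods into $n+1$ bundles. We do this so that *any* bundle touched in the process can be the one left out. If one of these bundles has few goods, we are done.
2. Otherwise we collect many bundles with many goods. Such bundles are almost unenvied, so we try to spread the leftover bundle thinly over them.
3. If either step is obstructed, the obstruction supplies $R$ interested agents again, and a potential has increased.

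## 3. Definitions and the main proposition

Give the empty bundle to every agent who values all goods at zero, and remove her. Set
$$k=\lceil 7/\varepsilon\rceil,\quad \delta=\frac1k,\quad b=k+4,\quad Q=4k^3,\quad R=2Q^2,\quad \gamma=\frac1{6Rk^3},\quad d=R(2R+1)b .$$
Thus $R=O(k^6)$ and $d=O(k^{13})$. Our bound on the pool will be
$$r=R(d+b)+Q^3k+3Rk(4Qk^2)^2+Q^2(6R^2k+kd)=O(k^{20}).$$
A set of goods is **big** if it has more than $2/\gamma$ elements.

### Caps

Let $\mu$ be the smallest positive value $v_i(g)$. The *levels* are $0$ and the numbers $(\mu/2)(1+\delta)^j$ for integers $j\ge0$. Write $x^+$ for the level following $x$.

A *cap vector* $c$ assigns a level $c_i$ to each agent. We write $c'>c$ if $c'\ge c$ coordinatewise and $c'\ne c$. The following notions are relative to a cap vector $c$.

- Agent $i$ **wants** $S$ if $v_i(S)\ge c_i^+$.
- A good $g$ is **large** for $i$ if $v_i(g)>\delta c_i$. It is **tiny** for $i$ if $v_i(g)\le\gamma c_i$. Let $w_i(S)$ be the value to $i$ of the goods of $S$ that are not tiny for her.
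- $S$ is **excessive for $i$** if $v_i(S)>(1+4\delta)c_i$ or $w_i(S)>(1+3\delta)c_i$. It is **excessive** if it is excessive for some agent.
- $S$ is **safe** if no proper subset of $S$ is excessive.

A superset of a set that is excessive for $i$ is excessive for $i$. Subsets of safe sets are safe. Raising caps keeps non-excessive sets non-excessive, and so keeps safe sets safe. We use four further facts.

**(F1)** *If $S$ is excessive for $i$, then $v_i(S)\ge (c_i^+)^+$. In particular, $i$ wants $S$.*

For $c_i>0$, use $(1+\delta)^2\le1+3\delta$. For $c_i=0$, we have $v_i(S)\ge\mu$.

**(F2)** *If $S+g$ is excessive for $i$ and $i$ does not want $S$, then $g$ is large for $i$.*

For $c_i>0$, we get $v_i(g)>2\delta c_i$. For $c_i=0$, we get $v_i(S)=0<v_i(g)$.

**(F3)** *Any $b$ goods that are large for $i$ form a set that is excessive for $i$. Hence a safe set has at most $b$ goods that are large for $i$.*

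This holds because $b\delta=1+4\delta$.

**(F4)** *If $S$ is big and safe, then for every $i$,*
$$w_i(S)\le(1+3\delta)c_i\qquad\text{and}\qquad v_i(S)\le(1+4\delta+\gamma)c_i\le2c_i .$$

Indeed, $S$ contains a good $g$ that is tiny for $i$, since otherwise a proper subset would be worth more than $2c_i$. Both bounds follow because $S-g$ is not excessive.

### States

A **state** is a pair $(X,c)$ in which every $X_i$ is safe and $v_i(X_i)\ge(1-\delta)c_i$.

A **solution** is an allocation $X$ with $|P(X)|\le r$ for which some cap vector $c$ satisfies
$$v_i(X_i)\ge(1-\delta)c_i,\qquad v_i(X_j-g)\le(1+6\delta)c_i\qquad\text{for all } i,j \text{ and } g\in X_j .$$
A solution is $(1-\varepsilon)$-EFX, because $(1-\delta)/(1+6\delta)\ge1-7\delta$. A state with at most $r$ unallocated goods gives a solution.

A state $(X,c)$ is **live** if there are $R$ distinct agents $t$, called *claimants*, each of whom wants a safe set $Z_t\subseteq P(X)$ and is assigned one of two types:

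- **Type A:** her bundle $X_t$ is big.
- **Type B:** $Z_t=U_t\cup K_t$ with $|K_t|\le b$. The sets $U_t$ of all type B claimants must form a chain under inclusion.

The sets $Z_t$ may overlap. A live state is always given together with this data.

**Proposition 3.** *Given a live state $(X,c)$, one can compute in polynomial time either a solution or a live state $(X',c')$ with $c'>c$.*

*Proof of Theorem 1.* It is shown in [7] that an allocation with fewer than $n$ unallocated goods and $(1+\varepsilon)v_i(X_i)\ge v_i(X_j-g)$ for all $i,j$ and $g\in X_j$ exists and can be found in polynomial time. This settles the case $n<R$.

If $n\ge R$, the empty allocation with $c=0$ is live. Every agent wants some singleton, singletons are safe, and we use type B with $U_t=\emptyset$. Now apply Proposition 3 repeatedly. In any state $c_i\le v_i(M)/(1-\delta)$, so each cap can rise only polynomially many times. We therefore reach a solution. ∎

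We also need a standard rounding lemma, proved by the vertex argument familiar from [15].

**Lemma 4 (splitting).** *Given a set $S$, an integer $s\ge1$, and $p$ nonnegative additive functions, one can find in polynomial time a partition $S=S_1\cup\dots\cup S_s\cup E$ with $|E|\le ps$ such that each given function $f$ satisfies*
$$f(S_j)\le f(S)/s\le f(S_j)+f(E)\qquad\text{for all } j.$$

*Proof.* Consider the polytope given by $x_{gj}\ge0$, $\sum_jx_{gj}=1$ for each $g\in S$, and $\sum_gf(g)x_{gj}=f(S)/s$ for each $f$ and $j$. It contains the point $x\equiv1/s$. A vertex has at most $|S|+ps$ positive coordinates, so it splits at most $ps$ goods. Put those goods in $E$, and let $S_j=\{g:x_{gj}=1\}$. ∎

**Convention.** The rest of the paper proves Proposition 3. Fix a live state $(X,c)$, and put $P=P(X)$. We describe a procedure that **stops** as soon as it finds a solution or a live state with caps $>c$. Each lemma below means that either we stop or its conclusion holds. We show that we must stop.

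## 4. Few goods can be blocked

**Lemma 5.** *At caps $c$, each agent has at most $(2R+1)b$ large goods in $P$.*

*Proof.* Let $F=P\setminus\bigcup_tZ_t$. While some agent has $b$ large goods in $F$, use (F3) to choose an inclusion-minimal excessive subset of these $b$ goods, and remove it from $F$. This gives disjoint safe sets $S_1,S_2,\dots$, each of size at most $b$. Let $u_j$ be an agent for whom $S_j$ is excessive.

Suppose we replace the bundle of $u_j$ by $S_j$ and raise her cap by one level. By (F1), the result is a state with caps $>c$. It is live in each of two cases.

- If $u_j$ is not a claimant, all $R$ claimants remain.
- If $u_j$ is a claimant and $u_j=u_l$ for some $l\ne j$, she still wants $S_l$, by (F1). She is then a type B claimant with $U_{u_j}=\emptyset$, and the other claimants remain.

So unless we stop, the $u_j$ are distinct claimants, and at most $R$ sets were removed. Thus $P$ is covered by at most $2R$ safe sets and the final $F$. Each of these sets contains at most $b$ large goods for any agent. ∎

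**Lemma 6.** *Let $(X',c')$ be a state with $c'>c$. Let $V\subseteq P(X')$ and $G\subseteq(P(X')\cap P)\setminus V$. Suppose that, at caps $c'$, every $g\in G$ has these two properties:*

- *$V+g$ is excessive;*
- *no agent for whom $V+g$ is excessive wants $V$.*

*Then $|G|\le d$.*

*Proof.* Work at caps $c'$, and fix an ordering of $V$. For each $g\in G$ we find an agent $t_g$ for whom $V+g$ is excessive, together with a safe subset of $V+g$ that she wants. This subset will consist of a prefix of $V$ and at most $b$ further goods.

Put $g$ last in the ordering. We maintain a prefix $U$ of $V+g$ and a set $K\subseteq(V+g)\setminus U$ such that:

> $U\cup K$ is excessive, and all goods of $K$ are large for every agent for whom $U\cup K$ is excessive.

Start with $U=V+g$ and $K=\emptyset$. While $U\ne\emptyset$, let $h$ be its last good, and apply the first rule that fits.

1. If $(U-h)\cup K$ is excessive, delete $h$ from $U$.
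2. If some agent for whom $U\cup K$ is excessive wants $(U-h)\cup K$, output that agent and that set, and end.
3. Otherwise move $h$ from $U$ to $K$. By (F2), the invariant is preserved.

If $U$ becomes empty, output an inclusion-minimal excessive subset of $K$ and an agent for whom it is excessive.

In both cases the output set is safe and the output agent $t_g$ wants it. Its goods from $K$ are large for $t_g$, so there are at most $b$ of them by (F3). Its other goods form a prefix of $V$.

Since $V+g$ is excessive for $t_g$, she does not want $V$. By (F2), $g$ is large for her at $c'$, and hence at $c$. By Lemma 5, each agent is $t_g$ for at most $(2R+1)b$ goods $g$. So if $|G|>d$, there are at least $R$ distinct agents $t_g$. The prefixes of $V$ form a chain, so these agents are type B claimants. Then $(X',c')$ is live, and we stop. ∎

## 5. Packing the pool into one extra bundle

A **run** takes the following input:

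- a state $(X^\circ,c^\circ)$ with $c^\circ\ge c$ and pool $P^\circ\subseteq P$;
- an agent $t$ and a safe set $Z\subseteq P^\circ$ that she wants, both at caps $c^\circ$;
- a *reserved* set $K\subseteq P^\circ$ with $|K|\le Rb$.

**Lemma 7.** *A run produces a set $I$ of agents containing $t$, disjoint sets $B_j$ for $j\in J:=I\cup\{0\}$, a set $D$, and caps $\varphi$, with the following properties.*

**(a)** *The sets arise from $B_0=Z$ and $B_i=X_i^\circ$ by adding goods of $P^\circ\setminus(Z\cup K)$. The goods of $P^\circ\setminus(Z\cup K)$ that are not added form $D$, and $|D|\le d$.*

**(b)** *$\varphi\ge c^\circ$, with equality outside $I$, and every $B_j$ is safe at $\varphi$.*

**(c)** *For every $f\in J$ there is a bijection $\sigma_f:I\to J-f$ all of whose pairs $(i,\sigma_f(i))$ are acceptable. A pair $(i,j)$ is **acceptable** if it is of one of two kinds:*

- ***firm:*** *$v_i(B_j)\ge\max\{\varphi_i,(c_i^\circ)^+\}$;*
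- ***at home:*** *$j=i$ and $\varphi_i=c_i^\circ$.*

*Proof.* We maintain an index $h\in J$, called the *hole*, a bijection $\tau:I\to J-h$, and two cap vectors $\varphi$ and $a$. Initially $I=\emptyset$, $B_0=Z$, $h=0$, and $\varphi=a=c^\circ$. There are two operations.

*Swap.* Choose an agent $i$ who wants $B_h$ at caps $a$. If $i\notin I$, add her to $I$, with $B_i=X_i^\circ$ and $\tau(i)=i$. Then exchange the values of $\tau(i)$ and $h$, and raise $a_i$ by one level.

*Grow.* Choose an unused good $g\in P^\circ\setminus(Z\cup K)$ such that $B_h+g$ is not excessive at $a$, and add it to $B_h$. Then, for each agent $i$, raise $\varphi_i$ one level at a time for as long as $B_h$ is excessive for $i$ at $\varphi$.

Begin with a swap by $t$, and continue until neither operation applies.

The operations maintain $c^\circ\le\varphi\le a$, with equality outside $I$, and they keep all $B_j$ safe at $\varphi$. This gives (b). They also maintain
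$$v_i(B_{\tau(i)})\ge a_i\ge(c_i^\circ)^+\qquad(i\in I).$$
Hence every pair of $\tau$ is firm, and the number of operations is polynomial.

At the end, give $B_{\tau(i)}$ to each $i\in I$, and $X_i^\circ$ to every other agent. With caps $a>c$, this is a state. Nobody wants $B_h$, and $B_h+g$ is excessive for every $g\in D$. Lemma 6 gives $|D|\le d$, which proves (a).

We prove (c) by induction over the operations. For $f=h$, the bijection $\tau$ always works.

A swap changes neither $\varphi$ nor any existing set $B_j$. If it adds an agent $i$ to $I$, extend each old $\sigma_f$ by the at-home pair $(i,i)$. The new index $i$ is the hole.

Now consider a growth step. Call an agent *raised* if her cap $\varphi_i$ increased in this step. Acceptable pairs of unraised agents stay acceptable. For a raised agent $i$, the pair $(i,h)$ is firm, by (F1).

Fix $f\ne h$, and let $\sigma$ be the old bijection for $f$. Put $j_0=f$, and while $j_{l-1}\neq h$ define
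$$i_l=\tau^{-1}(j_{l-1}),\qquad j_l=\sigma(i_l).$$
The map $\sigma\circ\tau^{-1}$ is injective and omits $f$ from its image. So the sequence has no repetition and reaches $h$.

The last agent of the sequence forms an acceptable pair with $h$, whether or not she is raised. Let $i_m$ be the first agent of the sequence who forms an acceptable pair with $h$. The agents before her are unraised, so the pairs $(i_l,j_l)$ for $l<m$ are acceptable. Modify $\tau$ by sending $i_l$ to $j_l$ for $l<m$, and $i_m$ to $h$. The result is an acceptable bijection onto $J-f$. ∎

For $f\in J$, let $X^f$ be the allocation that gives $B_{\sigma_f(i)}$ to each $i\in I$ and $X_i^\circ$ to every other agent. Then $(X^f,\varphi)$ is a state, and its pool lies in $B_f\cup D\cup K$. If $B_f$ is not big, this pool has at most $2/\gamma+d+Rb\le r$ goods, and we stop. So from now on,

$$\text{all the sets } B_j \text{ of every run are big.}\tag{1}$$

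### Openings

Fix a run and an index $f\in I$. In $X^f$, some agent $u$ holds $B_0$, and the pair $(u,0)$ must be firm. Define caps $\psi$ by
$$\psi_u=\max\{\varphi_u,(c_u^\circ)^+\},\qquad \psi_i=\varphi_i\quad(i\ne u).$$
Then $\psi>c$. We call the triple $(X^f,\psi,H)$, where $H=B_f$, the **opening** of the run at $f$.

A set $Y\subseteq P^\circ$ is **light** for this opening if $v_i(Y\cap X_i^f)\le\delta\,v_i(X_i^f)$ for every agent $i$.

Removing a light set $Y$ from all bundles of $X^f$ gives a state with caps $\psi$. Indeed, an agent in a firm pair keeps value at least $(1-\delta)\psi_i$. Every other agent keeps all of $X_i^\circ$ and has $\psi_i=c_i^\circ$. We call this the **reduced state**. Its pool contains $H\cup Y$.

## 6. Spreading the leftover bundle

The next lemma adds goods to $H$. Its hypothesis concerns a bounded list of agents, but outcome (ii) holds for all agents.

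**Lemma 8.** *Let $(X^f,\psi,H)$ be an opening, and let $Y$ be light for it. Let $A$ be a set of fewer than $2R$ agents that includes every agent whose bundle in $X^f$ meets $Y$. Let $T\subseteq Y$ satisfy $v_i(T)\le\delta^2\psi_i/2$ for all $i\in A$. Then we can find one of the following.*

**(i)** *A **witness**: an agent $u\notin A$ whose bundle $X_u^f$ is big and who, at caps $\psi$, wants a safe subset of $H\cup Y$.*

**(ii)** *A set $T'\subseteq T$ with $|T\setminus T'|\le6R^2k+kd$ and $v_i(H\cup T')\le(1+6\delta)\psi_i$ for every agent $i$.*

*Proof.* Work at caps $\psi$. The set $H$ is big and safe.

*Step 1: make room for the agents of $A$.* Use Lemma 4 to split $H$ into $S_1,\dots,S_k,E$. The functions are cardinality and, for each $i\in A$, the value $v_i-w_i$ of the goods tiny for $i$. Then $|E|\le2Rk$. Also $|H|/k>12Rk^2>|E|$, so every $S_j$ is nonempty.

Put $H_j=H\setminus S_j$. This is a proper subset of $H$, so it is not excessive.

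For $i\in A$, removing $S_j$ removes value at least $\delta\bigl(v_i(H)-w_i(H)\bigr)-|E|\gamma\psi_i$. By (F4), and since $(|E|+1)\gamma\le\delta^2/2$,
$$\begin{aligned}
v_i(H_j)&\le(1-\delta)v_i(H)+\delta\,w_i(H)+|E|\gamma\psi_i\\
&\le\bigl[(1-\delta)(1+4\delta)+\delta(1+3\delta)+(|E|+1)\gamma\bigr]\psi_i\\
&\le(1+4\delta-\delta^2/2)\,\psi_i .
\end{aligned}$$

Let $T_0$ consist of the goods of $T\setminus H$ that are tiny for every agent of $A$. Each agent of $A$ has at most $\delta^2/(2\gamma)=3Rk$ non-tiny goods in $T$. So $T_0$ omits at most $6R^2k$ goods of $T\setminus H$.

For $i\in A$, adding $T_0$ to $H_j$ increases $v_i$ by at most $\delta^2\psi_i/2$ and does not change $w_i$. Therefore

$$H_j\cup T_0\text{ is not excessive for any agent of }A\qquad(j=1,\dots,k).\tag{2}$$

*Step 2: add as much as possible.* Greedily choose an inclusion-maximal $L\subseteq T_0$ such that none of the $k$ sets $H_j\cup L$ is excessive. Each good of $H\cup L$ lies in at least $k-1$ of these sets. Averaging gives, for every agent $i$,
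$$v_i(H\cup L)\le\frac{1+4\delta}{1-\delta}\,\psi_i\le(1+6\delta)\psi_i.\tag{3}$$

*Step 3: suppose some agent $u\notin A$ wants some $H_j\cup L$.* This set is safe. If $X_u^f$ is big, then $u$ is a witness.

Otherwise, start from $X^f$, remove $L$ from all bundles, and replace the bundle of $u$ by $H\cup L$. Agent $u$ gets value at least $\psi_u$. Every other agent $i$ keeps value at least $(1-\delta)\psi_i$, since $L\subseteq Y$. The new bundle satisfies (3), and all other bundles are safe. The pool lies in $X_u^f\cup D\cup K$, so it has at most $2/\gamma+d+Rb\le r$ goods. This is a solution, and we stop.

*Step 4: suppose no agent outside $A$ wants any $H_j\cup L$.* Let
$$G_j=\{g\in T_0\setminus L:\ (H_j\cup L)+g\text{ is excessive}\}.$$
By the maximality of $L$, the sets $G_j$ cover $T_0\setminus L$. By (2), every agent for whom $(H_j\cup L)+g$ is excessive lies outside $A$, and so does not want $H_j\cup L$.

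Apply Lemma 6 to the reduced state with $V=H_j\cup L$. It gives $|G_j|\le d$, so $|T_0\setminus L|\le kd$. By (3), the set $T'=L\cup(T\cap H)$ satisfies (ii). ∎

We now combine many openings. They may come from different runs.

**Lemma 9.** *Let $(X^*,c^*)$ be a state. Let $W\subseteq P(X^*)$ satisfy $|P(X^*)\setminus W|\le R(d+b)$ and $v_i(W)\le2c_i^*$ for all $i$. Let $q\in\{1,Q\}$.*

*Suppose there are $qQ$ distinct agents $z$ whose bundles $X_z^*$ are big. Suppose each has an opening $(X^{(z)},\psi^{(z)},H^{(z)})$ of some run, such that:*

1. *$X_z^*\subseteq H^{(z)}$;*
2. *$W$ lies in the initial pool of that run and is covered by at most $q$ of its sets $B_j$;*
3. *the set $E_z=\{i:\psi_i^{(z)}>c_i^*\}$ has at most $q$ agents.*

*Then we stop.*

*Proof.* By condition 2, at most $q$ bundles of $X^{(z)}$ meet $W$. For each $z$ and each such bundle $X_i^{(z)}$, take the function $S\mapsto v_i(S\cap X_i^{(z)})$. Use Lemma 4 with these functions to split $W$ into $k$ parts, discarding at most $Q^3k$ goods. Each part is light for all the given openings.

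Divide the $qQ$ agents into $k$ groups of size $s=4qk^2$, and assign one part to each group.

Fix a group and its part $Y$. For each $z$ in the group, let $A_z$ initially be the set of at most $q$ agents whose bundle in $X^{(z)}$ meets $Y$. Use Lemma 4 to split $Y$ into $s$ sets $T_z$, one for each member of the group. The functions are the valuations of all agents in $\bigcup_z(A_z\cup E_z)$, where $z$ ranges over the group.

By condition 2, (1) and (F4), we have $v_i(W)\le2q\psi_i^{(z)}$ for every $i$. Hence, for $i\in A_z$,
$$v_i(T_z)\le\frac{2q\,\psi_i^{(z)}}{s}=\frac{\delta^2\psi_i^{(z)}}{2}.$$
So Lemma 8 applies to each $z$. If it returns a witness for some $z$, add that witness to $A_z$, and redo the splitting of $Y$ and the applications of Lemma 8. The set $Y$ and the openings stay fixed.

Suppose one $z$ collects $R$ witnesses. They are distinct, and their bundles are big and do not meet $Y$. So they are type A claimants in the reduced state of that opening. This state is live and has caps $\psi^{(z)}>c$, so we stop.

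Otherwise $|A_z|<q+R\le2R$ throughout. After at most $sR$ attempts, Lemma 8 returns a set $T_z'$ for every $z$ in the group. The last splitting uses at most $3Rs$ functions, so it discards at most $3Rs^2$ goods.

Do this for every group, and then add $T_z'$ to $X_z^*$ for every $z$. For $i\notin E_z$,
$$v_i(X_z^*\cup T_z')\le v_i(H^{(z)}\cup T_z')\le(1+6\delta)\psi_i^{(z)}\le(1+6\delta)c_i^* .$$
For $i\in E_z$, (F4) and the splitting give
$$v_i(X_z^*\cup T_z')\le(1+4\delta+\gamma)c_i^*+\frac{2c_i^*}{s}\le(1+6\delta)c_i^* .$$
All other bundles are safe, and no agent has lost a good. The number of unallocated goods is at most
$$R(d+b)+Q^3k+3Rks^2+Q^2(6R^2k+kd)\le r .$$
So we have a solution. ∎

## 7. Proof of Proposition 3

### A run that involves many agents

Suppose some run has $|I|\ge Q$. Apply Lemma 9 with $(X^*,c^*)=(X^0,\varphi)$, $W=B_0$ and $q=1$. The requirements on $W$ follow from Lemma 7, (1) and (F4).

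Choose any $Q$ agents $z\in I$, and give each the opening at $f=\sigma_0(z)$. Then $X_z^*=B_f=H^{(z)}$ is big, $W$ is covered by $B_0$, and $\psi^{(z)}$ differs from $\varphi$ in at most one coordinate. So we stop.

From now on, every run therefore has $|I|<Q$, and hence at most $Q$ sets $B_j$.

Since $R=2Q^2$, we can choose $Q^2$ claimants of $(X,c)$ of the same type. In each case we apply Lemma 9 to these agents with $q=Q$.

### Claimants of type A

For each chosen claimant $t$, perform a run from the original state $(X,c)$, with agent $t$, set $Z_t$ and $K=\emptyset$. Let $D^*$ be the union of the sets $D$ of these runs, so $|D^*|\le Rd$.

From the first run, take $(X^*,c^*)=(X^0,\varphi)$ and $W=B_0\setminus D^*$. Then $P(X^*)\setminus W\subseteq D^*$, and $v_i(W)\le2c_i^*$ by (F4). In every run, $W\subseteq P\setminus D$, so $W$ is covered by that run's sets $B_j$. This gives condition 2.

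Choose an opening for each chosen claimant $z$ as follows.

- If $z$ belongs to the set $I$ of the first run, use that run's opening at $\sigma_0(z)$. Then $X_z^*=H^{(z)}$, which is big.
- Otherwise $X_z^*=X_z$, which is big because $z$ has type A. Use the opening of her own run at $f=z$. There $H^{(z)}=B_z\supseteq X_z$.

In both cases condition 1 holds. Outside the set $I$ of the run used, $\psi_i^{(z)}=c_i\le c_i^*$, which gives condition 3. By Lemma 9 we stop.

### Claimants of type B

Let $K$ be the union of the sets $K_t$ of the chosen claimants, so $|K|\le Rb$. This time we perform the runs in succession, starting from $(X,c)$. Call an agent *touched* once she has belonged to the set $I$ of some run. While some chosen claimant is untouched:

1. Take an untouched chosen claimant $t$ whose set $U_t$ is largest.
2. Perform a run from the current state, with agent $t$, set $Z_t$ and reserved set $K$.
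3. Replace the current state by the state $(X^0,\varphi)$ of this run.

Each run has a valid input. Pools only shrink and caps only rise, so the sets $Z_t$ remain safe. An untouched claimant has her original cap, so she still wants her set. After the run for $t$, the pool contains $K$ and also $B_0\supseteq U_t$. Every chosen claimant $t'$ who is still untouched has $U_{t'}\subseteq U_t$, so $Z_{t'}$ is still in the pool.

After at most $Q^2$ runs, all chosen claimants are touched. Let $(X^*,c^*)$ be the final state, and let $D^*$ be the union of the sets $D$ of all the runs. Put $W=B_0\setminus(D^*\cup K)$, where $B_0$ comes from the last run.

Then $|P(X^*)\setminus W|\le R(d+b)$, and $v_i(W)\le2c_i^*$ by (F4). The set $W$ lies in the initial pool of every run, and it avoids $K$ and that run's set $D$. This gives condition 2.

For each chosen claimant $z$, take the last run with $z\in I$, and use its opening at $\sigma_0(z)$. Later runs do not change her bundle, so $X_z^*=H^{(z)}$, which is big. The caps $\varphi$ of this run are at most $c^*$, and $\psi^{(z)}$ differs from $\varphi$ in at most one coordinate. So conditions 1 and 3 hold, and by Lemma 9 we stop.

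### Running time

Whether a set is wanted or excessive can be tested directly. Inclusion-minimal excessive subsets are found by greedy deletion. We perform at most $Q^2$ runs, each with polynomially many operations, and the proof of Lemma 7 constructs the bijections $\sigma_f$. Lemma 9 makes polynomially many calls to Lemmas 4 and 8. All levels that occur are rationals of polynomial bit length.

This proves Proposition 3, and with it Theorem 1. ∎
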